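\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\operatorname{H}}
\newcommand{\Inf}{\operatorname{I}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\HNN}{\operatorname{HNN}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\betti}{\beta_1^{(2)}}
\newcommand{\Jnew}{J^{\mathrm{new}}}
\newcommand{\Jlead}{J^{\mathrm{lead}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
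\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{center}
{\LARGE\bf W$^*$-superrigidity for Bernoulli actions of \vspace{0.5ex}\\ HNN extensions and amalgams of amenable groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\Gamma$ be a non-amenable HNN extension or amalgamated free product of amenable groups over an infinite subgroup. We prove that all Bernoulli actions of $\Gamma$ are cocycle superrigid with countable targets, and that they are W$^*$-superrigid if $\Gamma$ has no non-trivial finite normal subgroup. More generally, the class of groups that are either amenable or Bernoulli cocycle superrigid is closed under graphs of groups with infinite edge groups. For non-amenable groups acting on a tree with amenable stabilizers, this confirms the conjecture that superrigidity is equivalent to the vanishing of the first $\ell^2$-Betti number.
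\end{abstract}

\section{Introduction and statement of main results}

A free ergodic probability measure preserving (p.m.p.) action $\Gamma \actson (X,\mu)$ is called \emph{W$^*$-superrigid} if it can be reconstructed from the II$_1$ factor $\rL^\infty(X) \rtimes \Gamma$: every free ergodic p.m.p.\ action with an isomorphic crossed product is conjugate to it. Fima and Vaes \cite{FV10} established this property for the Bernoulli actions, and many generalized Bernoulli actions, of $\HNN(A,\Sigma,\theta)$ when $A$ has property (T), $\Sigma$ is infinite amenable and $\Sigma \cap \theta(\Sigma) = \{e\}$. Property (T) enters their argument twice.
\begin{itemize}
\item It is used to identify the Cartan subalgebra $\rL^\infty(X)$, so that an isomorphism of factors yields an orbit equivalence.
\item Through Popa's cocycle superrigidity theorem \cite{Po05}, it turns this orbit equivalence into a conjugacy.
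\end{itemize}
The first step no longer requires rigidity. Ioana \cite{Io12} and Vaes \cite{Va13} proved uniqueness of the Cartan subalgebra for very general amalgamated free products and HNN extensions, and Zhao \cite{Zh26} recently proved it for the Bernoulli actions of all non-amenable groups. For Bernoulli actions, the whole problem therefore lies in the second step.

Call an infinite countable group $\Gamma$ \emph{Bernoulli superrigid} if, for every Bernoulli action $\Gamma \actson X = (X_0,\mu_0)^\Gamma$ and every countable group $\Lambda$, every measurable cocycle $\Gamma \times X \to \Lambda$ is cohomologous to a group homomorphism. Popa proved this for groups with an infinite normal subgroup with the relative property (T) \cite{Po05} and for products of an infinite and a non-amenable group \cite{Po06}. Peterson and Sinclair \cite{PS09} treated groups whose von Neumann algebra is $\rL^2$-rigid, and Ioana and Tucker-Drob treated non-amenable inner amenable groups, see \cite{TD14}. The property passes from a wq-normal subgroup to the ambient group, and it is a measure equivalence invariant \cite{BT18}. For the corresponding W$^*$-superrigidity theorems, see \cite{Io10,IPV10,Dr26}.

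According to a conjecture usually attributed to Popa, none of these sources of rigidity should be needed: every non-amenable group with $\betti(\Gamma) = 0$ should be Bernoulli superrigid (see \cite{PS09,Io17,BT18}). Amalgams and HNN extensions of \emph{amenable} groups over infinite subgroups form a basic test case. Their $\ell^2$-Betti numbers vanish, but their vertex groups are as far from superrigid as possible. We settle this case, as part of the following combination theorem. All actions on trees are assumed to be without inversion.

\begin{theorem}\label{thm.main}
Let $\Gamma$ be a countable non-amenable group acting on a tree. Assume that all edge stabilizers are infinite and that every vertex stabilizer is either amenable or Bernoulli superrigid. Then $\Gamma$ is Bernoulli superrigid.
\end{theorem}

There is no assumption of finite generation, of malnormality or of an approximation property. When all stabilizers are amenable, we get a complete answer.

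\begin{theorem}\label{thm.char}
Let $\Gamma$ be a countable non-amenable group acting on a tree with amenable vertex stabilizers and without proper invariant subtree. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is Bernoulli superrigid.
\item $\betti(\Gamma) = 0$.
\item All edge stabilizers are infinite.
\end{enumerate}
\end{theorem}

Together with Zhao's theorem, Theorem \ref{thm.main} has the following consequence.

\begin{theorem}\label{thm.Wstar}
Let $\Gamma$ be as in Theorem \ref{thm.main} and assume that $\Gamma$ has no non-trivial finite normal subgroup. Then $\Gamma \actson (X_0,\mu_0)^\Gamma$ is W$^*$-superrigid for every non-trivial standard probability space $(X_0,\mu_0)$.
\end{theorem}

In particular, for plain Bernoulli actions, the theorem of Fima and Vaes stays true when ``$A$ has property (T)'' is replaced by ``$A$ is amenable''. One example is the Baumslag--Gersten group, an HNN extension of $\mathrm{BS}(1,2)$ over $\Z$. Another is the double of $\Z^2 \rtimes \Z$ along $\Z$, where $\Z$ acts by a hyperbolic matrix. This double has no infinite subgroup with the relative property (T), is not inner amenable, and its non-trivial elements have amenable centralizers. Theorem \ref{thm.main} can also be iterated. Applying it twice covers Higman's group on four generators, which is an amalgam of two copies of $\mathrm{BS}(1,2) *_\Z \mathrm{BS}(1,2)$ over a free group.

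We do not prove the conjecture for arbitrary groups. Our method also needs the target group to be countable, whereas \cite{Po05,Po06,PS09} allow closed subgroups of the unitary group of a II$_1$ factor.

The proof of Theorem \ref{thm.main} is indirect. In Section \ref{sec.amenable} we show that on an amenable subgroup, a cocycle either untwists or is sensitive to noise at all but finitely many group elements. If a cocycle untwists on no vertex stabilizer, this sensitivity and the tree together give $\Gamma$ a weak form of the Haagerup property. In Section \ref{sec.proper} we show that this weak Haagerup property and the vanishing of $\betti(\Gamma)$ force \emph{all} cocycles to untwist. Both steps rest on an entropy inequality, proven in Section \ref{sec.entropy}.

Several ideas come from earlier work. The comparison of a cocycle with its deformation, and Lemma \ref{lem.untwist}, are Popa's \cite{Po05}, see also \cite{Fu06}. We measure entropy in finite models, following Bowen \cite{Bo08}. Austin \cite{Au16} and Kerr and Li \cite{KL19} encoded cocycles on sparse graphs, under integrability or finite entropy assumptions that are not available here. Our sampling argument is a twisted version of the principle of Hayes \cite{Ha14} and Seward \cite{Se18} that singular spectrum carries no entropy. The edges counted in Lemma \ref{lem.new} form a variant of the free minimal spanning forest \cite{LPS04}, and decoding along a slowly varying height function is inspired by spatial coupling in coding theory \cite{KRU10}.

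\section{Preliminaries}

\subsection{Some notations}

All groups are countable and all probability spaces are standard. We write Bernoulli actions as $(gx)_h = x_{hg}$. If $\alpha$ is a function on a p.m.p.\ $\Gamma$-space, we put $\alpha_g(\omega) = \alpha(g\omega)$ and $\alpha_\Gamma = (\alpha_g)_{g \in \Gamma}$. We view a pair $(a,g) \in \Gamma \times \Gamma$ as an \emph{edge} from its \emph{base point} $g$ to $ag$. Paths may traverse edges in both directions.

We denote Shannon entropy by $\Ent$ and mutual information by $\Inf$. If $\alpha$ is a random subset of a set with at most $N$ elements and $\E|\alpha| \leq r \leq N$, subadditivity and concavity of entropy give
\begin{equation}\label{eq.sparse}
\Ent(\alpha) \leq r \bigl(1 + \log (N/r)\bigr) \; .
\end{equation}

\subsection{Noise and untwisting of cocycles}\label{subsec.noise}

Fix a Bernoulli action $\Gamma \actson (X,\mu) = (X_0,\mu_0)^\Gamma$, a countable group $\Lambda$ and a cocycle $c : \Gamma \times X \to \Lambda$, so that $c(gh,x) = c(g,hx)c(h,x)$. We say that $c$ is \emph{constant on} a subgroup $\Gamma_0$ if $c(g,\cdot\,)$ is essentially constant for all $g \in \Gamma_0$. We say that $c$ \emph{untwists on} $\Gamma_0$ if $c$ is cohomologous to a cocycle that is constant on $\Gamma_0$.

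For $0 < t \leq 1$, equip $X_0 \sqcup \{*\}$ with the measure $t \mu_0 + (1-t)\delta_*$ and put $W = (X_0 \sqcup \{*\})^\Gamma$. Given $(x,w) \in X \times W$, define $x' \in X$ by $x'_h = x_h$ if $w_h = *$ and $x'_h = w_h$ otherwise. The pairs $(x,x')$ and $(x',x)$ have the same distribution. Define a random equivalence relation on $\Gamma$ by
$$g \sim h \quad\text{if and only if}\quad c(g,x)^{-1} c(g,x') = c(h,x)^{-1} c(h,x') \; .$$
By the cocycle identity,
\begin{equation}\label{eq.sim}
ag \sim g \quad\text{if and only if}\quad c(a,gx) = c(a,gx') \; .
\end{equation}
Put $\psi_t(g) = \Prob(g \not\sim e)$. Since $\psi_t(gh^{-1}) = \Prob(g \not\sim h)$, the function $\psi_t$ is symmetric, subadditive and conditionally of negative type. Approximating $c(g,\cdot\,)$ by functions of finitely many coordinates, we see that $\psi_t \to 0$ pointwise as $t \to 0$.

On $\rL^2(X \times W, \ell^2 \Lambda)$, and in the same way over any extension of $X \times W$, define the unitaries
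$$(U_g \eta)(\omega) = c(g,x)^{-1} \cdot \eta(g\omega) \cdot c(g,x') \; ,$$
using left and right translation on $\ell^2 \Lambda$. They satisfy $U_g U_h = U_{hg}$. If $\xi$ denotes the constant function $\delta_e$, the pointwise scalar product of $U_g \xi$ and $U_h \xi$ is the indicator function of $\{g \sim h\}$.

The next lemma is a variant of results in \cite{Po05}. We include the proof.

\begin{lemma}\label{lem.untwist}
Let $\Gamma_0 < \Gamma$ be an infinite subgroup.
\begin{enumerate}
\item If $\sup_{g \in \Gamma_0} \psi_{1/m}(g) < 1/2$ for some integer $m \geq 1$, then $c$ untwists on $\Gamma_0$.
\item If $c$ untwists on $\Gamma_0$ and is constant on an infinite subgroup of $\Gamma_0$, then $c$ is constant on $\Gamma_0$.
\item If $c$ is constant on both $\Gamma_0$ and $g \Gamma_0 g^{-1}$, then $c(g,\cdot\,)$ is essentially constant.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Take $t = 1/m$ and let $\eta$ be the element of minimal norm in the closed convex hull of $\{U_g \xi \mid g \in \Gamma_0\}$. Then $\eta$ is a $\Gamma_0$-invariant vector that only depends on $(x,x')$. Its values are non-negative functions on $\Lambda$ with sum at most $1$, and $\langle \eta,\xi \rangle > 1/2$. The set where $\eta$ has a coordinate larger than $1/2$ is $\Gamma_0$-invariant and non-null, hence conull by ergodicity. This coordinate is unique. Denoting it by $u(x,x') \in \Lambda$, we have
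$$u(gx,gx') = c(g,x) \, u(x,x') \, c(g,x')^{-1} \quad\text{for all}\;\; g \in \Gamma_0 \; .$$
Consider the Bernoulli action on $Y = X \times \{1,\ldots,m\}^\Gamma$, with uniformly distributed colors. For $x \in X$ and $y = (\tilde{x},i) \in Y$, define $x^k \in X$ by $x^k_h = \tilde{x}_h$ if $i_h \leq k$ and $x^k_h = x_h$ otherwise. Every pair $(x^{k-1},x^k)$ has the same distribution as $(x,x')$. So $v(x,y) := u(x^0,x^1) \cdots u(x^{m-1},x^m)$ satisfies
$$v(gx,gy) = c(g,x) \, v(x,y) \, c(g,\tilde{x})^{-1} \quad\text{for all}\;\; g \in \Gamma_0 \; .$$
The function $(y_1,y_2) \mapsto \min_{\lambda \in \Lambda} \mu\{x \mid v(x,y_1) \neq v(x,y_2)\lambda\}$ is $\Gamma_0$-invariant, hence essentially constant. The space of measurable maps $X \to \Lambda$ is separable for convergence in measure, so this constant is $0$. Therefore $v(x,y) = v_1(x) v_2(y)$ for measurable maps $v_1,v_2$. Then $v_1(gx)^{-1} c(g,x) v_1(x)$ is a.e.\ equal to a function of $y$, and so is constant.

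2 and 3. Suppose that $u : X \to \Lambda$ satisfies $u(hx) = \delta_1(h) u(x) \delta_2(h)^{-1}$ for all $h$ in an infinite subgroup. This subgroup leaves the non-null set $\{(x,y) \in X \times X \mid u(x) = u(y)\}$ invariant, so $u$ is essentially constant. Apply this to the map untwisting $c$ on $\Gamma_0$, respectively to $c(g,\cdot\,)$.
\end{proof}

\subsection{Sofic actions}\label{subsec.sofic}

Fix a free ultrafilter and let $\cS$ be the metric ultraproduct of the groups $\Sym(n)$. It acts on the ultraproduct of the measure algebras of the sets $\{1,\ldots,n\}$. A \emph{model} of a free p.m.p.\ action $\Gamma \actson Z$ consists of a measure preserving embedding $j$ of the measure algebra of $Z$ into this ultraproduct and a homomorphism $\sigma : \Gamma \to \cS$ such that $j(gE) = \sigma_g j(E)$. The action is \emph{sofic} if it has a model.

In that case, for every finite valued measurable function $\alpha$ on $Z$, there is a sequence of finite sets $V$, maps $\sigma : \Gamma \to \Sym(V)$ with $\sigma_e = \mathrm{id}$, and colorings $(\alpha^v)_{v \in V}$ such that the following holds for all finite $K \subset \Gamma$.
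\begin{itemize}
\item The proportion of $v \in V$ such that $g \mapsto \sigma_g v$ is injective on $K$ and $\sigma_g \sigma_h v = \sigma_{gh} v$ for all $g,h \in K$, tends to $1$. We call such $v$ \emph{$K$-regular}.
\item For a uniformly random $v$, the distribution of $(\alpha^{\sigma_g v})_{g \in K}$ converges to that of $(\alpha_g)_{g \in K}$.
\end{itemize}

We use the following consequence of the Ornstein--Weiss theorem \cite{OW80}: \emph{a free p.m.p.\ action of an amenable group has a model, and any two of its models are conjugate by an element of $\cS$} (see \cite[Section 1]{Pa10} and also \cite{ES10}). The next lemma is the amalgamation argument of these two papers.

\begin{lemma}\label{lem.sofic}
If $\Gamma$ acts on a tree with amenable vertex stabilizers, every free p.m.p.\ action $\Gamma \actson Z$ is sofic.
\end{lemma}
\begin{proof}
By Bass--Serre theory, $\Gamma$ is the fundamental group of a countable graph of amenable groups. Choose a model for the action of each vertex group on $Z$. Proceeding along a maximal subtree of the graph, conjugate these models so that adjacent ones have the same restriction to the edge group. They then share the same embedding $j$.

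Each remaining edge gives a stable letter $g$ with relations $g h g^{-1} = \theta(h)$ for $h$ in an edge group $\Sigma$. Both $(j, h \mapsto \sigma_h)$ and $(j(g\,\cdot\,), h \mapsto \sigma_{\theta(h)})$ are models of $\Sigma \actson Z$. Let $\sigma_g \in \cS$ conjugate the first to the second. All defining relations of $\Gamma$ now hold, and $j$ is equivariant.
\end{proof}

\subsection{The first $\ell^2$-Betti number}\label{subsec.betti}

Let $K \subset \Gamma$ be finite. A \emph{triangle based at $g$} consists of the edges $(a,g)$, $(b,ag)$, $(ba,g)$, where $a,b,ba \in K$. Denote by $\cZ_K$ the space of $\vartheta \in \ell^2(K \times \Gamma)$ satisfying
\begin{equation}\label{eq.triangle}
\vartheta(ba,g) = \vartheta(a,g) + \vartheta(b,ag)
\end{equation}
on all triangles. Denote by $\cB_K \subset \cZ_K$ the closure of the space of coboundaries $(a,g) \mapsto \varphi(ag) - \varphi(g)$ with $\varphi \in \ell^2 \Gamma$. By the definition of Cheeger and Gromov \cite{CG85}, $\betti(\Gamma) = 0$ means the following. For every finite $F \subset \Gamma$ and $\delta > 0$, and for all large enough finite $K \supset F$, the closure of the image of the restriction map $\cZ_K \to \cZ_F / \cB_F$ has von Neumann dimension at most $\delta$.

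We also consider measurable fields of closed subspaces of $\ell^2(K \times \Gamma)$ over a p.m.p.\ action $\Gamma \actson \Omega$ that are equivariant under right translation. These are modules over $\rL^\infty(\Omega) \rtimes \Gamma$. If $P$ is the field of orthogonal projections, the dimension is $\sum_{a \in K} \E \langle P \delta_{(a,e)}, \delta_{(a,e)} \rangle$, and the rank--nullity formula holds for bounded equivariant fields of operators.

Finally, if $\Gamma$ acts on a tree and all vertex and edge stabilizers are infinite amenable, then $\betti(\Gamma) = 0$. See \cite{CG85} and \cite[Theorem 6.54]{Lu02}.

\section{An entropy inequality}\label{sec.entropy}

A factor of small entropy says little about a fixed function of a Bernoulli process. We need a stronger statement, in which the group is cut into layers and a function on one layer may be decoded using all coordinates in the higher layers.

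\begin{lemma}\label{lem.entropy}
Let $\Gamma \actson Z$ be a free sofic action and let $\Gamma \actson W = W_0^\Gamma$ be any Bernoulli action. Let $f : Z \to \R$ be measurable and put $\ell = \lfloor f \rfloor$. Let $\zeta$ and $B$ be finite valued measurable functions on $Z \times W$ with the following properties.
\begin{itemize}
\item[(a)] $B$ is a measurable function of $z$ and of the $w_g$ with $\ell_g = \ell_e$.
\item[(b)] $B$ is a measurable function of $z$, of $\zeta_\Gamma$, of the $w_g$ with $\ell_g > \ell_e$ and of the $B_g$ with $f_g > f_e$.
\end{itemize}
If $\Theta : Z \times W \to [-1,1]$ only depends on $z$ and on $m$ fixed coordinates of $w$, then
$$\bigl\| \, \E(\Theta \mid z,\zeta_\Gamma,B_\Gamma) - \E(\Theta \mid z) \, \bigr\|_1 \leq 2m \sqrt{\Ent(\zeta)} \; .$$
\end{lemma}

In (a) and (b), it is understood that the variables that do not meet the stated condition are replaced by a blank symbol.

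\begin{proof}
Put $\Theta^\circ = \Theta - \E(\Theta \mid z)$. We must prove that $\E(\Psi \Theta^\circ) \leq 2m \sqrt{\Ent(\zeta)}$ for every function $\Psi$ of $(z,\zeta_\Gamma,B_\Gamma)$ with values in $[-1,1]$.

{\bf Reduction to local rules.} A \emph{local rule} is a function of finitely many translates of a finite valued function $\alpha$ on $Z$ and of finitely many $w_g$, read through a finite partition of $W_0$. We make the following approximations in this order, each with an arbitrarily small error in probability.

First approximate $\Psi$, and the function in (b), by functions that read finitely many of their arguments, through finite partitions. Denote the second approximation by $\widehat{B}$. Next approximate $\zeta$, $\Theta$ and the function in (a) in the same way, keeping the same $m$ coordinates for $\Theta$. Finally, round $f$ down to $2^{-n}\Z$ and truncate it to $[-n,n]$. On a given finite subset of $\Gamma$, with probability tending to $1$, this preserves the values of $\ell$ and the order of the values of $f$.

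All functions are now local rules, $f$ is a function of $\alpha$, property (a) holds exactly, and $\Prob(B \neq \widehat{B})$ is arbitrarily small. Add to $\zeta$ the variable that equals $B$ if $B \neq \widehat{B}$ and is blank otherwise. Then (b) holds exactly as well. Both $\Ent(\zeta)$ and $\E(\Psi\Theta^\circ)$ have changed by arbitrarily small amounts. So we may assume that $W_0$ is finite and that (a) and (b) are identities between local rules, valid for all inputs.

{\bf Entropy in a finite model.} Take $V$, $\sigma$ and $(\alpha^v)$ as in Section \ref{subsec.sofic}, and let $w = (w^v)_{v \in V}$ be i.i.d.\ in $W_0$. Applying the local rules to $(\alpha^{\sigma_g v}, w^{\sigma_g v})_g$ defines $f^v$, $\ell^v$, $\zeta^v$, $B^v$, $\Psi^v$ and $\Theta^{\circ,v}$. The first two are deterministic. Choose a finite set $K$ containing all group elements that appear in the rules and in their compositions. Put
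$$\Xi = \bigl( (\zeta^v)_{v \in V} \, , \, (B^v)_{v \text{ not $K$-regular}} \bigr) \; .$$
By subadditivity and concavity, $\Ent(\Xi) \leq |V| \Ent(\zeta) + o(|V|)$.

For $k \in \Z$, denote by $w^{[k]}$ and $B^{[k]}$ the restrictions to $\{v \mid \ell^v = k\}$, and define $w^{[>k]}$ similarly. By (a), $B^{[k]}$ is a function of $w^{[k]}$, hence independent of $w^{[>k]}$. By (b), going through the vertices by decreasing value of $f^v$, we can compute $B^{[k]}$ from $\Xi$ and $w^{[>k]}$. Therefore
$$\Ent(B^{[k]}) = \Inf(B^{[k]} ; \Xi \mid w^{[>k]}) \leq \Inf(w^{[k]} ; \Xi \mid w^{[>k]}) \; .$$
By the chain rule, the right hand sides add up to $\Inf(w;\Xi) \leq \Ent(\Xi)$. So $D := (\zeta^v,B^v)_{v \in V}$ satisfies
$$\Ent(D) \leq 2|V| \Ent(\zeta) + o(|V|) \; .$$

{\bf Conclusion.} We finish with a standard estimate, see e.g.\ \cite{RZ15}. For $K$-regular $v$, the variable $\Psi^v$ is a function of $D$, and $\Theta^{\circ,v}$ has mean zero. For each possible value $d$ of $D$, put $M_d = \sum_v \Psi^v(d) \, \Theta^{\circ,v}$, where the sum runs over the $K$-regular $v$. Changing one coordinate of $w$ changes $M_d$ by at most $2m$. The bounded differences inequality \cite{Mc89} gives $\E \exp(\lambda M_d) \leq \exp(\lambda^2 m^2 |V| / 2)$ for all $\lambda > 0$. By Jensen's inequality,
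$$\lambda \, \E(M_d \mid D = d) \leq \lambda^2 m^2 |V|/2 - \log \Prob(D = d) \; .$$
Averaging over $d$ and optimizing in $\lambda$, we find $\E M_D \leq m \sqrt{2 |V| \Ent(D)}$. Since $|V|^{-1} \E M_D$ converges to $\E(\Psi \Theta^\circ)$, the lemma follows.
\end{proof}

\section{A dichotomy for amenable subgroups}\label{sec.amenable}

We keep the notations of Section \ref{subsec.noise}. In this section, $\Gamma$ is an arbitrary group.

\begin{proposition}\label{prop.amenable}
Let $A < \Gamma$ be amenable. Assume that for some integer $m \geq 1$, we have $\psi_{1/m}(a) \leq 1/8$ for infinitely many $a \in A$. Then $c$ untwists on $A$. In particular, if $c$ is constant on an infinite subgroup of $A$, then $c$ is constant on $A$.
\end{proposition}
\begin{proof}
Put $t = 1/m$.

{\bf Claim.} Every $g \in A$ satisfies $\psi_t(g) \leq 1/4$ or $\psi_t(g) \geq 3/4$.

Fix $g \in A$ and let $\Theta$ be the indicator function of $\{g \sim e\}$. Choose an ordered set $D \subset A$ of $N \geq 2$ elements on which $\psi_t \leq 1/8$. Let $q \in \{0,1\}^A$ be an independent i.i.d.\ family with $\Prob(q_h = 1) = p := N^{-1/2}$. For $h \in A$, put $n(h) = ah$, where $a$ is the first element of $D$ with $q_{ah} = 1$. Since $q$ is independent of $\sim$, the probability that $n(h)$ is undefined or that $n(h) \not\sim h$ is at most $1/8 + (1-p)^N$.

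Let $\cJ$ be the random graph of all edges $(b,h) \in DgD^{-1} \times A$ with $q_h = q_{bh} = 1$ and $bh \sim h$. When $n(e)$ and $n(g)$ are defined, they are equivalent if and only if they are connected in $\cJ$. So the indicator function $\Theta'$ of the event that they are defined and connected in $\cJ$ satisfies
\begin{equation}\label{eq.guess}
\Prob(\Theta \neq \Theta') \leq 1/4 + 2(1-p)^N \; .
\end{equation}

By \cite{OW80}, the orbit relation of the free action $A \actson \{0,1\}^A$ is hyperfinite. This gives an equivariant random partition of $A$ into finite tiles such that the expected number of $b \in DgD^{-1}$ outside the tile of $e$ is at most $p$. In each tile, choose equivariantly a spanning forest of the restriction of $\cJ$. Let $\cJ'$ consist of these forests and of all edges of $\cJ$ between distinct tiles. Then $\cJ'$ and $\cJ$ have the same connected components.

Put $\zeta = \{b \mid (b,e) \in \cJ'\}$. The number of edges of the forest in a tile is at most the number of points of the tile with $q_h = 1$. By mass transport, $\E|\zeta| \leq 2p$. Since $|DgD^{-1}| \leq N^2$, it follows from \eqref{eq.sparse} that $\Ent(\zeta) \to 0$ as $N \to \infty$.

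The action $A \actson X \times W$ is a Bernoulli action. Apply Lemma \ref{lem.entropy} to this action, with $Z = \{0,1\}^A$ and with $f$ and $B$ constant. Approximating $\Theta$ by functions of finitely many coordinates, we get that $\|\E(\Theta \mid q,\zeta_A) - \E \Theta\|_1 \to 0$. Since $\Theta'$ is a function of $(q,\zeta_A)$,
$$\Prob(\Theta \neq \Theta') = \E\bigl(\Theta'(1-\Theta) + (1-\Theta')\Theta\bigr) \geq \min\{\psi_t(g), 1-\psi_t(g)\} - o(1) \; .$$
Together with \eqref{eq.guess}, this proves the claim.

By the claim and subadditivity, $\Sigma = \{g \in A \mid \psi_t(g) \leq 1/4\}$ is a subgroup. It is infinite, so $c$ untwists on $\Sigma$ by Lemma \ref{lem.untwist}. Replace $c$ by a cohomologous cocycle that is constant on $\Sigma$. Now every $\psi_t$ vanishes on $\Sigma$, so the claim applies for every $m$. Given $g \in A$, take $m$ with $\psi_{1/m}(g) \leq 1/4$. The same argument shows that $c$ untwists on a subgroup containing $\Sigma$ and $g$. By Lemma \ref{lem.untwist}.2, $c(g,\cdot\,)$ is constant. This proves both statements.
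\end{proof}

\section{Superrigidity from a weak Haagerup property}\label{sec.proper}

A \emph{ray} in $\Gamma$ is an infinite sequence $(g_n)$ of distinct elements such that the set $\{g_{n+1} g_n^{-1} \mid n \geq 0\}$ is finite. We call $\psi : \Gamma \to [0,\infty)$ \emph{locally proper} if $\psi$ is unbounded on every ray.

\begin{theorem}\label{thm.proper}
Let $\Gamma$ be a non-amenable group with $\betti(\Gamma) = 0$, all of whose free p.m.p.\ actions are sofic. If $\Gamma$ admits a locally proper function $\psi$ that is conditionally of negative type, then $\Gamma$ is Bernoulli superrigid.
\end{theorem}

Throughout this section, we fix such $\Gamma$ and $\psi$, a cocycle $c$ as in Section \ref{subsec.noise}, and a finite symmetric set $S \ni e$ that generates a non-amenable subgroup. Adding $1 - \delta_e$ to $\psi$, we may assume that $\psi(g) > 0$ for all $g \neq e$.

The values of $c$ may have infinite entropy. We therefore only record which points of a sparse sample are equivalent for $\sim$. For $0 < p < 1/4$, let $q \in \{0,1\}^\Gamma$ be an independent i.i.d.\ family with $\Prob(q_g = 1) = p$. Put
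$$k = \lceil p^{-2/3} \rceil \; , \qquad F = S^{3k} \; , \qquad J = \{a \in F \mid q_e = q_a = 1 \;\text{and}\; a \sim e\} \; .$$
Let $\cF_p$ be the $\sigma$-algebra generated by $x$, $q$ and $J_\Gamma$.

\begin{lemma}\label{lem.crucial}
Fix $0 < t \leq 1$ and $\Theta \in \rL^1(X \times W)$. Then $\|\E(\Theta \mid \cF_p) - \E(\Theta \mid x)\|_1 \to 0$ as $p \to 0$.
\end{lemma}

We first deduce the theorem from this lemma. This is where non-amenability is used.

\begin{proof}[Proof of Theorem \ref{thm.proper}]
By Kesten's criterion, the operator $|S|^{-1} \sum_{s \in S} s$ has norm $\rho < 1$ in the regular representation. Fix $t = 1/m$ such that $\psi_t \leq (1-\rho)/200$ on $S$. Consider the self-adjoint contraction $T = |S|^{-1} \sum_{s \in S} U_s$. Let $\chi : [-1,1] \to [0,1]$ be a Lipschitz function that equals $0$ on $[-1,\rho]$ and $1$ on $[(1+\rho)/2,1]$. The vector $v = \chi(T)\xi$ satisfies $\|v\| \leq 1$ and
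\begin{equation}\label{eq.close}
\|\xi - v\|^2 \leq \frac{2}{1-\rho} \, \langle (1-T)\xi,\xi \rangle \leq \frac{1}{100} \; .
\end{equation}
Fix $g \in \langle S \rangle$ and let $\Phi \in \rL^1(X \times W)$ be the pointwise scalar product of $v$ and $U_g v$. We claim that $\Phi$ is constant.

Put $\eta = p^{-1} q_e \, \xi$. The vectors $U_h(\eta - \xi) = (p^{-1} q_h - 1) U_h \xi$, $h \in \Gamma$, are mutually orthogonal. They span a copy of the regular representation, on which $T$ has norm $\rho$. Hence $\chi(T)(\eta - \xi) = 0$, that is, $v = \chi(T)\eta$. By Jackson's theorem, there are real polynomials $P_k$ of degree at most $k$ with $\|\chi - P_k\|_\infty = O(1/k)$. Since $\|\eta\| = p^{-1/2}$, we get that $\|v - P_k(T)\eta\| \to 0$ as $p \to 0$.

The pointwise scalar product of $P_k(T)\eta$ and $U_g P_k(T) \eta$ is a linear combination of the functions $q_h \, q_{h'g} \, 1_{\{h \sim h'g\}}$ with $h,h' \in S^k$. These are $\cF_p$-measurable as soon as $g \in S^k$. So $\|\Phi - \E(\Phi \mid \cF_p)\|_1 \to 0$, and Lemma \ref{lem.crucial} implies that $\Phi = \varphi(x)$ is a function of $x$.

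On the other hand, $\Phi$ is a limit of linear combinations of the functions $1_{\{h \sim h'\}}$, which are symmetric in $(x,x')$ by \eqref{eq.sim}. Hence $\varphi(x) = \varphi(x')$ a.s. The noise operator $\varphi_0 \mapsto \E(\varphi_0(x') \mid x)$ has norm at most $1-t$ on the mean zero functions in $\rL^2(X)$. Applying this to bounded functions of $\varphi$, we conclude that $\varphi$ is constant. This proves the claim.

By \eqref{eq.close}, $\|\Phi - 1_{\{g \sim e\}}\|_1 \leq 1/5$. Since $\Phi$ is constant, every $g \in \langle S \rangle$ satisfies $\psi_t(g) \leq 1/5$ or $\psi_t(g) \geq 4/5$. But $\psi_t(e) = 0$ and $|\psi_t(sg) - \psi_t(g)| \leq 1/200$ for $s \in S$. So $\psi_t \leq 1/5$ on $\langle S \rangle$, and $c$ untwists on $\langle S \rangle$ by Lemma \ref{lem.untwist}.1. We may thus assume that $c$ is constant on $\langle S \rangle$. The argument also applies to every finite symmetric set containing $S$. By Lemma \ref{lem.untwist}.2, $c$ is constant on $\Gamma$.
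\end{proof}

\subsection{A Gaussian height function}

To prove Lemma \ref{lem.crucial}, we reveal the random graph $\cJ = \{(a,g) \mid a \in J_g\}$ in an order for which most edges can be predicted. Fix $t$ and $p$, and make the following choices.
\begin{itemize}
\item Take a finite symmetric set $K \supset F$ as in Section \ref{subsec.betti}, with $\delta = p$. Fix any $0 < \gamma \leq p \, |K|^{-2}$.
\item Approximate the maps $c(b,\cdot\,)$, $b \in K$, by maps $\tilde{c}(b,\cdot\,)$ that only depend on the coordinates in a finite set $R \ni e$. Let $\err$ be the indicator function of the event that $\tilde{c}(b,x') \neq c(b,x')$ for some $b \in K$. We arrange that $|K| \, \E(\err) \leq \gamma/2$.
\item Put $L = 4|F|/p$ and $\kappa = \exp(-\varepsilon \psi)$, which is positive definite for every $\varepsilon > 0$ by Schoenberg's theorem. Let $(f_g)_{g \in \Gamma}$ be a centered Gaussian process with $\E(f_g f_h) = L^2 \kappa(gh^{-1})$, independent of $(x,w,q)$, and put $\ell_g = \lfloor f_g \rfloor$. As $\varepsilon \to 0$, the law of $f_e$ is fixed and $f_g - f_e \to 0$ in probability. We take $\varepsilon$ so small that $\ell$ is constant on $RK$ with probability at least $1 - \gamma/2$.
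\end{itemize}
Call $g \in \Gamma$ \emph{clean} if $\err_h = 0$ for all $h \in Kg$ and $\ell$ is constant on $RKg$. The probability that $g$ is not clean is at most $\gamma$. A triangle is called clean if it is based at a clean point.

Almost surely, the $f_g$ are distinct. Fix a linear order on $F$. We say that $(b,h)$ \emph{precedes} $(a,g)$ if either $f_h > f_g$, or $h = g$ and $b < a$. We call an edge $(b,g) \in K \times \Gamma$ \emph{high} if $\err_g = 0$ and $f_h > f_e + 1$ for all $h \in Rg$.

Define $\Jnew$ as the set of $a \in J$ such that $e$ and $a$ are \emph{not} joined by a path made of high edges and of edges of $\cJ$ that precede $(a,e)$.

\begin{lemma}\label{lem.new}
We have $\E |\Jnew| \leq 4p$.
\end{lemma}
\begin{proof}
Let $\cZ \subset \ell^2(K \times \Gamma)$ be the random subspace of functions that satisfy \eqref{eq.triangle} on all clean triangles. Call an edge of $\cJ$ \emph{leading} if some finitely supported, integer valued $\vartheta \in \cZ$ is non-zero on this edge and vanishes on all edges of $\cJ$ that precede it. Put $\Jlead = \{a \in J \mid (a,e) \;\text{is leading}\}$.

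{\bf Claim 1.} We have $\E|\Jlead| \leq 3p$.

Let $\cH \subset \ell^2(\cJ)$ be the closure of the space of restrictions to $\cJ$ of elements of $\cZ$. The defect in \eqref{eq.triangle} maps $\cZ \ominus \cZ_K$ injectively into the $\ell^2$-space of the triangles that are not clean. So $\dim(\cZ \ominus \cZ_K) \leq |K|^2 \gamma \leq p$. By the choice of $K$, the restriction of $\cZ_K$ to $F \times \Gamma$ is contained in the sum of $\cB_F$ and a module of dimension at most $p$. The restriction to $\cJ$ of the coboundary of $\varphi$ only depends on the values of $\varphi$ on $\{g \mid q_g = 1\}$, so these restrictions span a module of dimension at most $p$. Altogether, $\dim \cH \leq 3p$.

Let $f^{(n)}$ be obtained by rounding $f$ down to $2^{-n}\Z$ and truncating to $[-n,n]$. Partition the edges $(a,g) \in \cJ$ into finitely many blocks $\cJ_1,\cJ_2,\ldots$ according to the value of $(f^{(n)}_g,a)$. Order the blocks first by decreasing $f^{(n)}_g$ and then by increasing $a$. Let $\cH_i$ be the space of elements of $\cH$ that vanish on the blocks before $\cJ_i$. The restriction map $\cH_i \to \ell^2(\cJ_i)$ has kernel $\cH_{i+1}$. So the dimensions of the closures of the images add up to $\dim \cH$. In particular, the expected number of $a$ such that $\delta_{(a,e)}$ belongs to one of these images is at most $3p$.

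Suppose that $(a,e)$ is leading, as witnessed by $\vartheta$. For large $n$, the function $f^{(n)}$ separates the base points of the finitely many edges in the support of $\vartheta$. If $(a,e) \in \cJ_i$, it follows that $\vartheta|_\cJ \in \cH_i$ and that its restriction to $\cJ_i$ is a non-zero multiple of $\delta_{(a,e)}$. Claim 1 now follows from Fatou's lemma.

Next, put $f'_g = f_g - 4\kappa(g)$, so that
\begin{equation}\label{eq.shift}
f'_g - f'_e = f_g - f_e + 4(1-\kappa(g)) \; .
\end{equation}
Denote by $\Jnew(f')$ the set defined in the same way as $\Jnew$, with $f'$ in place of $f$. Clean triangles and leading edges always refer to $f$.

{\bf Claim 2.} We have $\Jnew(f') \subset \Jlead$.

Take $a \in \Jnew(f')$. Let $C$ be the connected component of $e$ in the graph made of the $f'$-high edges and of the edges of $\cJ$ that $f'$-precede $(a,e)$. Then $a \notin C$. The function $\vartheta_0(b,g) = 1_C(bg) - 1_C(g)$ on $K \times \Gamma$ satisfies \eqref{eq.triangle} on all triangles, is non-zero at $(a,e)$ and vanishes on the $f'$-high edges. By \eqref{eq.shift}, an edge that $f$-precedes $(a,e)$ also $f'$-precedes it. So $\vartheta_0$ vanishes on all edges of $\cJ$ that $f$-precede $(a,e)$.

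Declare two edges in the support of $\vartheta_0$ adjacent if they belong to a common clean triangle. Let $\cE$ be the connected component of $(a,e)$ for this adjacency, and put $\vartheta = \vartheta_0 1_\cE$. On each clean triangle, $\vartheta$ either vanishes or equals $\vartheta_0$. So $\vartheta$ satisfies \eqref{eq.triangle} on all clean triangles. It remains to prove that $\cE$ is finite.

We may assume that $\cE$ has more than one element, so that every $(b,g) \in \cE$ belongs to a clean triangle. Then $\err_g = 0$. Following a chain of clean triangles from $(a,e)$ to $(b,g)$, we also find that $\ell_h = \ell_e$, and hence $f_h - f_e > -1$, for all $h \in Rg$. Since $(b,g)$ is not $f'$-high, some $h \in Rg$ satisfies $f'_h - f'_e \leq 1$. By \eqref{eq.shift}, this $h$ satisfies $\kappa(h) > 1/2$. As $\sqrt{\psi}$ is subadditive and $R$ is finite, $\psi$ is bounded on the set of base points of $\cE$. This set is connected under left multiplication by $K$. If it were infinite, it would contain a ray by K\"onig's lemma, contradicting local properness. This proves Claim 2.

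Finally, $f_g = \kappa(g) f_e + f^\perp_g$, where the process $f^\perp$ is independent of $f_e$. Passing from $f$ to $f'$ just translates the single Gaussian variable $f_e$, of variance $L^2$, by $-4$. So the probability of any event changes by at most $4/L$. Since $(x,w,q)$ is independent of $f$, the two claims give
$$\E|\Jnew| \leq \E|\Jnew(f')| + 4|F|/L \leq 3p + p \; . \qedhere$$
\end{proof}

\subsection{Proof of Lemma \ref{lem.crucial}}

Let $Z$ be the space of triples $z = (x,q,f)$. The action $\Gamma \actson Z$ is free, because of $q$, and hence sofic. Define
$$B = \{a \in F \mid q_e = q_a = 1 \;\text{and}\; \tilde{c}(a,x') = c(a,x)\} \quad\text{if $\ell$ is constant on $R$,}$$
and $B = \emptyset$ otherwise. Then $B$ satisfies condition (a) of Lemma \ref{lem.entropy}. Put
$$\zeta = (\err \, , \, B \mathbin{\triangle} J \, , \, \Jnew) \; .$$
When $e$ is clean, $\err = 0$ and $B = J$. Taking $\gamma$ small enough, the first two components of $\zeta$ therefore have joint entropy at most $p$. By Lemma \ref{lem.new} and \eqref{eq.sparse},
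\begin{equation}\label{eq.small}
\Ent(\zeta) \leq p + 4p \bigl(1 + 3k \log |S| - \log(4p)\bigr) \; .
\end{equation}
Since $pk \to 0$, this tends to $0$ as $p \to 0$.

We now verify condition (b). Suppose that we are given $z$, $\zeta_\Gamma$, the $w_h$ with $\ell_h > \ell_e$ and the $B_g$ with $f_g > f_e$. We then know $J_g$ whenever $f_g > f_e$, and we know $x'_h$ whenever $f_h > f_e + 1$. We also know which edges are high. We go through $a \in F$ in increasing order and decide whether $a \in J$.

When we reach $a$, we know all edges of $\cJ$ that precede $(a,e)$. On such an edge $(b,g)$ we know $c(b,gx')$, because it equals $c(b,gx)$ by \eqref{eq.sim}. On a high edge $(b,g)$ we know $c(b,gx')$ as well, because it equals $\tilde{c}(b,gx')$, which only depends on the $x'_h$ with $h \in Rg$. There are two cases.

{\bf Case 1.} A path of such edges joins $e$ to $a$. The cocycle identity then determines $c(a,x')$, and hence whether $a \in J$.

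{\bf Case 2.} There is no such path. Then $a \in J$ if and only if $a \in \Jnew$, which is recorded in $\zeta$.

In this way we recover $J$, and then $B$. So (b) holds.

The $\sigma$-algebra generated by $(z,\zeta_\Gamma,B_\Gamma)$ contains $\cF_p$. Moreover $\E(\Theta \mid z) = \E(\Theta \mid x)$ is $\cF_p$-measurable for all $\Theta \in \rL^1(X \times W)$. So Lemma \ref{lem.entropy} and \eqref{eq.small} prove Lemma \ref{lem.crucial} for bounded $\Theta$ that depend on finitely many coordinates of $w$. The general case follows by density. \qed

\section{Proof of Theorems \ref{thm.main} and \ref{thm.char}}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Denote the tree by $\cT$ and note that all vertex stabilizers are infinite. Let $c$ be a cocycle as in Section \ref{subsec.noise}. The restriction of a Bernoulli action to a subgroup is again a Bernoulli action, so $c$ untwists on every Bernoulli superrigid subgroup.

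{\bf Case 1.} The cocycle untwists on some vertex stabilizer. We may assume that $c$ is constant on $\Stab v$. If $v'$ is adjacent to $v$, then $c$ is constant on an infinite subgroup of $\Stab v'$. It follows that $c$ is constant on $\Stab v'$: use Proposition \ref{prop.amenable} if $\Stab v'$ is amenable, and Lemma \ref{lem.untwist}.2 if it is Bernoulli superrigid. Since $\cT$ is connected, $c$ is constant on all vertex stabilizers. By Lemma \ref{lem.untwist}.3, $c$ is constant on $\Gamma$.

{\bf Case 2.} The cocycle untwists on no vertex stabilizer. We derive a contradiction. All vertex stabilizers are now amenable. So $\betti(\Gamma) = 0$, and all free p.m.p.\ actions of $\Gamma$ are sofic by Lemma \ref{lem.sofic}. By Proposition \ref{prop.amenable}, for every $m$ and every vertex $v$, we have $\psi_{1/m} > 1/8$ on all but finitely many elements of $\Stab v$.

As in \cite{AW81}, choose $m_1 < m_2 < \cdots$ growing so fast that $\sum_i \psi_{1/m_i}$ converges pointwise on $\Gamma$. Fix a vertex $v_0$ and put
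$$\psi(g) = \operatorname{d}_\cT(v_0,gv_0) + \sum_{i=1}^\infty \psi_{1/m_i}(g) \; .$$
Then $\psi$ is symmetric, subadditive and conditionally of negative type, and its restriction to every vertex stabilizer is proper. We claim that $\psi$ is locally proper.

Suppose that $\psi$ is bounded on a ray $(g_n)$. Let $\cT_0$ be a finite subtree containing $v_0$ and all the vertices $g_n g_{n+1}^{-1} v_0$. The subtrees $g_n^{-1} \cT_0$ and $g_{n+1}^{-1} \cT_0$ intersect, so $\cT_1 = \bigcup_n g_n^{-1} \cT_0$ is a subtree. It has finite diameter, because $\psi(g_n)$ is bounded.

Each vertex $v$ belongs to only finitely many of the $g_n^{-1} \cT_0$. Indeed, otherwise there is an $n_0$ with $g_n v = g_{n_0} v$ for infinitely many $n$. The corresponding $g_{n_0}^{-1} g_n$ would form an infinite subset of $\Stab v$ on which $\psi$ is bounded. It follows that $\cT_1$ is locally finite, and hence finite. But then some vertex does belong to infinitely many of the $g_n^{-1} \cT_0$. This contradiction proves the claim.

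By Theorem \ref{thm.proper}, $c$ untwists on $\Gamma$, contrary to the assumption of Case 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.char}]
Statement 3 implies statement 1 by Theorem \ref{thm.main}, and statement 2 by Section \ref{subsec.betti}.

Conversely, suppose that an oriented edge has a finite stabilizer, and let $\cE$ be its orbit. Let $b(g) \in \ell^2(\cE)$ be the signed indicator function of the edges of $\cE$ on the geodesic from a fixed vertex $v_0$ to $gv_0$. Then $b$ is a $1$-cocycle. If $b$ were bounded, $\Gamma$ would fix a vertex of the tree obtained by contracting all other edges, and this would give a proper invariant subtree. So $b$ is unbounded. Since $\ell^2(\cE)$ embeds into $\ell^2 \Gamma$ and $\Gamma$ is non-amenable, we get $\betti(\Gamma) > 0$, see \cite{PT07}.

Summing modulo $2$ over the cosets of the finite stabilizer, the uniform Bernoulli action on $\{0,1\}^\Gamma$ factors onto $\{0,1\}^\cE$. On this factor, $c(g,y) = \langle b(g^{-1}), y \rangle$ is a $\Z$-valued cocycle. Suppose that its lift to $\{0,1\}^\Gamma$ untwists. For independent $y_1,y_2$, the random variables $c(g,y_1) - c(g,y_2)$, $g \in \Gamma$, then form a tight family. This is impossible, since they are sums of an unbounded number of non-constant i.i.d.\ terms. So $\Gamma$ is not Bernoulli superrigid.
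\end{proof}

\section{W$^*$-superrigidity}

We use the main theorem of \cite{Zh26}: \emph{if $\Gamma$ is a countable non-amenable group and $\Gamma \actson X$ is a Bernoulli action with a non-trivial standard base, then $\rL^\infty(X)$ is the unique Cartan subalgebra of $\rL^\infty(X) \rtimes \Gamma$ up to unitary conjugacy.} The passage from cocycle superrigidity to conjugacy is the one of \cite{Po05}.

\begin{proof}[Proof of Theorem \ref{thm.Wstar}]
Let $\Lambda \actson Y$ be a free ergodic p.m.p.\ action with $\rL^\infty(Y) \rtimes \Lambda \cong \rL^\infty(X) \rtimes \Gamma$. By \cite{Zh26} and Singer's theorem \cite{Si55}, there is an orbit equivalence $\Delta : X \to Y$. Define the cocycle $c$ by $\Delta(gx) = c(g,x)\Delta(x)$. Theorem \ref{thm.main} provides a measurable map $u : X \to \Lambda$ and a homomorphism $\delta : \Gamma \to \Lambda$ such that $\Delta'(x) := u(x)\Delta(x)$ satisfies $\Delta'(gx) = \delta(g) \Delta'(x)$.

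On each level set of $u$, the map $\Delta'$ is injective and measure preserving. Since $\Delta'$ is invariant under $\ker \delta$ and $\Gamma$ acts freely, the translates of a non-null level set by $\ker \delta$ are essentially disjoint. So $\ker \delta$ is a finite normal subgroup, and hence trivial.

If $\Delta'(x_1) = \Delta'(x_2)$, then $x_2 = gx_1$ for some $g \in \Gamma$. By freeness, $\delta(g) = e$, so that $x_1 = x_2$. Thus $\Delta'$ is injective and piecewise measure preserving, and is therefore an isomorphism of probability spaces. It maps $\Gamma$-orbits onto $\Lambda$-orbits, so $\delta$ is surjective. The pair $(\delta,\Delta')$ is the required conjugacy.
\end{proof}

\end{document}
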